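\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ub}{\mathbb{U}}
\newcommand{\Hc}{\mathscr{H}}
\newcommand{\Ec}{\mathscr{E}}
\newcommand{\Vc}{\mathscr{V}}
\newcommand{\Nc}{\mathscr{N}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Rc}{\mathscr{R}}
\newcommand{\Oc}{\mathscr{O}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aff}{\mathrm{Aff}}

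\title{Endomorphisms of $\Pb^k$ with Robustly Infinitely Many Attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that having finitely many attractors is not a dense property among holomorphic endomorphisms of $\Pb^k$. For all but finitely many pairs $(k,d)$ with $k,d\geq2$, and in particular for $k=2$ and $d$ large, there is a non-empty open set of endomorphisms of degree $d$ each of which has infinitely many attracting cycles. These cycles move holomorphically over the whole open set. Thus the holomorphic form of Palis' finitude conjecture is false, and the countable bound on the number of minimal quasi-attractors is attained robustly. We also obtain endomorphisms with infinitely many attractors of positive entropy.
\end{abstract}

\section{Introduction}
Let $f$ belong to the space $\Hc_d(\Pb^k)$ of holomorphic endomorphisms of $\Pb^k$ of degree $d\geq2$. An open set $U\neq\varnothing$ with $f(U)\Subset U$ is a \textit{trapping region}, and $\cap_{n\geq0}f^n(U)$ is its \textit{attracting set}. An attracting set with a dense orbit is an \textit{attractor}, and a decreasing intersection of attracting sets is a \textit{quasi-attractor}. The simplest attractors are the attracting cycles, or \textit{sinks}. This paper is about how many attractors there can be.

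When $k=1$ there are at most $2d-2$ sinks, by Fatou and Julia. In any dimension, Taflin \cite{taflin}, building on work of Dinh \cite{dinh}, used attracting currents to show that $f$ has at most countably many minimal quasi-attractors. For $k\geq2$ this bound is reached. Gavosto \cite{gavosto} and Buzzard \cite{buzzard} carried the Newhouse phenomenon \cite{newhouse} over to the complex setting, and Buzzard found infinitely many sinks on a residual subset of an open subset of $\Hc_d(\Pb^2)$. See also \cite{biebler}.

In these constructions each new sink is created by moving the parameter, and it is only known to survive in a smaller window. They are therefore compatible with the conjecture of Palis \cite{palis} that systems with finitely many attractors are dense. The results of Tedeschini-Lalli--Yorke \cite{tly} and Gorodetski--Kaloshin \cite{gk} even indicate that such sinks coexist in infinite number only with probability zero. In the other direction, Berger \cite{berger} obtained infinitely many sinks at every parameter of locally generic families of finite smoothness, see also \cite{bcp}. For polynomial maps of $\Cb^2$, Martens, Palmisano and Tao \cite{mpt} showed that infinitely many sinks can persist together along submanifolds of codimension two. Our main result is that they can do so on an open set.

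\begin{theorem}\label{th-main}
There are integers $d_0$ and $k_0$ with the following property. Let $k,d\geq2$ with $d\geq d_0$ or $k\geq k_0$. There exist a non-empty connected open set $\Omega\subset\Hc_d(\Pb^k)$ and holomorphic maps $p_n\colon\Omega\to\Pb^k$, $n\geq1$, such that for every $f\in\Omega$ the points $p_n(f)$ belong to pairwise distinct sinks of $f$.
\end{theorem}

So endomorphisms with finitely many attractors are neither dense nor of full measure, and by \cite{taflin} every $f\in\Omega$ has exactly $\aleph_0$ minimal quasi-attractors. We make no attempt to estimate $d_0$ and $k_0$. The theorem follows from a local statement in which the perturbation is an arbitrary holomorphic map.

\begin{theorem}\label{th-local}
There are a polynomial map $P\colon\Cb^2\to\Cb^2$ and a bounded open set $\Oc\subset\Cb^2$ such that, for every $m\geq0$, there is $\epsilon>0$ with the following property. Every holomorphic map $F\colon\Oc\times\Db^m\to\Cb^2\times\Cb^m$ which is uniformly $\epsilon$-close to $(p,z)\mapsto(P(p),0)$ has infinitely many sinks, and they depend holomorphically on $F$. Moreover, $P$ can be chosen to have a fixed point where its differential vanishes.
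\end{theorem}

This also applies to invertible maps.

\begin{corollary}\label{cor-aut}
For every $k\geq4$ there is a polynomial automorphism of $\Cb^k$ such that all holomorphic self-maps of $\Cb^k$ close enough to it, in the compact-open topology, have infinitely many sinks.
\end{corollary}

Sinks have zero entropy, and one may hope that chaotic attractors, at least, are finite in number. A short suspension argument shows that they are not. Here we do not claim robustness.

\begin{corollary}\label{cor-chaos}
For every $k\geq5$ there are endomorphisms of $\Pb^k$ with infinitely many pairwise disjoint attractors of positive entropy.
\end{corollary}

Let us describe the proof of Theorem \ref{th-local}. We build a piecewise holomorphic map $H$ which has a sink and which is a renormalization of itself. The point is to make $H$ an \emph{attracting} fixed point of the renormalization operator. Then every map near $H$ is infinitely renormalizable, its renormalizations converge to $H$, and each of them contributes a sink.

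Zooming magnifies perturbations, so they have to cancel along orbits. Each piece of $H$ moves one coordinate and leaves the other idle. Perturbations of the moving coordinate are corrected by replacing each map by a long word with the same value. Perturbations of the idle coordinate are cancelled by repeating each step in several M\"obius frames. The words are far too long to be built into $H$. They are stored in the digits of a point, and $H$ only reads them.

Several ideas come from elsewhere. Piecewise affine maps of the plane were used as computers by Moore \cite{moore}. Reliability through self-simulation is due to G\'acs \cite{gacs} for cellular automata, see also \cite{drs}. Cancelling systematic errors by averaging over frames, without exact inverses, is a technique of quantum control \cite{vk,bg}. We also use Weil's description of rigidity by cocycles \cite{weil} and the approximation method of Anders\'en and Lempert \cite{al}. That renormalizations can approximate very general maps was shown by Turaev \cite{turaev}.

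Section \ref{sec-basic} sets up the first order calculus of piecewise maps. Section \ref{sec-words} constructs self-correcting words in one variable. The attracting fixed point is obtained in Section \ref{sec-renorm}. In Section \ref{sec-final} we deduce the statements above and list some open questions.

\section{Basic facts about piecewise maps and their perturbations}\label{sec-basic}
We identify a vector field $w(x)\partial_x$ with the function $w$, and we write $h^*w=(Dh)^{-1}(w\circ h)$ in any dimension. The polynomial vector fields on $\Cb$ of degree at most $1$ and at most $2$ form spaces denoted by $\af$ and $\gf$. The space $\gf$ is invariant under M\"obius maps. A non-zero number $\rho$ also stands for the map $x\mapsto\rho x$.

\subsection{Systems, errors and simulations}
A \textit{system} $S$ consists of two discs $O\Subset O^*$ centered at $0$, finitely many \textit{states} $q$, a copy $X_q$ of $\Cb^2$ for each state, and finitely many \textit{pieces}. A piece $\pi$ has a source $q$ and a target $q'$. It is a map $S_\pi$ from a domain $\Omega_\pi\subset X_q$ to $X_{q'}$ of one of the forms
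$$(x,y)\mapsto(g_\pi(x),y)\ \text{ on }U_\pi\times O,\qquad (x,y)\mapsto(x,g_\pi(y))\ \text{ on }O\times U_\pi.$$
Here $g_\pi$ is univalent near $\overline{U_\pi}$, and $U_\pi$ and $g_\pi(U_\pi)$ are relatively compact in $O^*$. We speak of $x$-pieces and $y$-pieces. The coordinate on which $g_\pi$ acts is \textit{active} and the other is \textit{idle}. Pieces with the same source are of the same kind and their domains have disjoint closures.

An \textit{error} is a family $v=(v_\pi)$ of bounded holomorphic vector fields $v_\pi=(v^x_\pi,v^y_\pi)$ on the sets $\Omega_\pi$. Errors form a Banach space $\Ec(S)$ for the supremum norm. The perturbed system $S^v$ has pieces $S_\pi+DS_\pi\cdot v_\pi$. An error is a \textit{product} if each $v^x_\pi$ depends only on $x$ and each $v^y_\pi$ only on $y$. It is \textit{idle-affine} if $v_\pi=(0,a_\pi(x)+b_\pi(x)y)$ on $x$-pieces and $v_\pi=(a_\pi(y)+b_\pi(y)x,0)$ on $y$-pieces.

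\begin{definition}
A simulation of a system $S'$ by a system $S$ consists of the following data. Each state $q$ of $S'$ has a chart $\phi_q$. It is an invertible affine map, acting on each coordinate separately, from $X_q$ to the space of some state of $S$, and it sends the bidisc $O^*\times O^*$ of $S'$ into that of $S$. Each piece $\pi$ of $S'$, from $q$ to $q'$, has a path $\pi_1,\ldots,\pi_n$ of pieces of $S$. The maps $h_j=S_{\pi_j}\circ\cdots\circ S_{\pi_1}\circ\phi_q$, with $h_0=\phi_q$, must satisfy
$$h_{j-1}(\overline{\Omega_\pi})\subset\Omega_{\pi_j}\quad(1\leq j\leq n),\qquad h_n=\phi_{q'}\circ S'_\pi.$$
\end{definition}

For small $v$, following the same paths with $S^v$ gives a perturbation $(S')^{v'}$. The map $v\mapsto v'$ is holomorphic near $0$, and by the chain rule its derivative at $0$ is
\begin{equation}\label{eq-L}
(Lv)_\pi=\sum_{j=1}^nh_{j-1}^*v_{\pi_j}.
\end{equation}
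The operator $L$ preserves products. Simulations can be composed, and their operators then compose.

A \textit{gauge} of a system $S$ is a family $u=(u_q)$ of bounded holomorphic vector fields on $O^*\times O^*$. Its \textit{coboundary} is the error
$$(\delta u)_\pi=u_q-S_\pi^*u_{q'}.$$
The sum \eqref{eq-L} telescopes on coboundaries, so $L(\delta u)=\delta(\phi^*u)$, where $\phi^*u$ is the pull-back of $u$ by the charts. Finally, suppose that $u(v)$ is a gauge of $S'$ which is bounded and linear in $v$, and that we use the charts $\phi_q\circ(\id+u_q(v))$ on a slightly smaller bidisc. Then $v\mapsto v'$ is still holomorphic, and its derivative at $0$ becomes $v\mapsto Lv+\delta u(v)$.

\subsection{Elementary maps}
Let $R=\Zb[i,1/6]$ and let $\Ub$ be the multiplicative group generated by $i$, $2$ and $3$. The ring $R$ is a principal ideal domain, dense in $\Cb$, and $\Ub$ is dense in the union of the real and imaginary axes. Let $\Aff$ be the group of maps $ax+b$ with $a\in\Ub$ and $b\in R$. Put
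$$\Psi(x)=\frac{x}{1+x},\qquad\Phi(x)=\frac{x}{\sqrt{1+x^2}}.$$
These are the time one maps of the vector fields $-x^2$ and $-x^3/2$, whose flows we denote by $\Psi^t$ and $\Phi^t$. For $t\in\Ub$ we have $\Psi^t=t^{-1}\circ\Psi\circ t$ and $\Phi^{t^2}=t^{-1}\circ\Phi\circ t$.

A map on a compact set is \textit{elementary} if it is a composition of elements of $\Aff$ and of the maps $\Psi^{\pm1}$, $\Phi^{\pm1}$, each of the latter being applied to a set on which the flow is defined up to time $\pm1$. It is an \textit{elementary M\"obius map} if $\Phi^{\pm1}$ does not occur. Inverses of elementary maps are elementary. Since $1/x=1-\Psi(x-1)$ and we can rotate by $i$, the map $1/x$ is elementary on every closed disc avoiding $0$.

\begin{lemma}\label{le-approx}
The flow of a polynomial vector field is a uniform limit of elementary maps on every compact set where it is defined. Consequently, given disjoint closed discs $B_1,\ldots,B_n$ and open discs $B'_1,\ldots,B'_n$, there is an elementary map $\psi$ on $\cup B_j$ with $\psi(B_j)\subset B'_j$.
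\end{lemma}
\begin{proof}
By the Lie--Trotter formulas for sums and brackets, the vector fields with the first property form a real Lie algebra. It contains $1$, $i$, $x^2$, $ix^2$ and $x^3$, by the relations above. These fields generate all polynomial fields, since $[x^m,x^n]=(n-m)x^{m+n-1}$. For the second point, shrink the discs and move them into the $B'_j$, keeping them disjoint. This isotopy is generated by a time-dependent field which is affine on each moving disc. By Runge's theorem, it can be approximated by a polynomial field which is piecewise constant in time.
\end{proof}

The next lemma provides the frames used to cancel idle errors. We need one family of even size and one of odd size.

\begin{lemma}\label{le-frames}
Let $B$ be a closed disc and let $A$ be a finite set, some of whose elements are marked. Consider subsets of $A$ of cardinality $4$ or $9$, called families. Assume that each family has exactly one marked element and that each unmarked element lies in exactly one family. Then there are elementary M\"obius maps $h_a$ on $B$, $a\in A$, with pairwise disjoint images in $\Db$, such that $h_a\in\Aff$ if $a$ is marked and
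\begin{equation}\label{eq-balanced}
\sum_{a\in\Fc}h_a^*w=0\quad\text{for every family }\Fc\text{ and every }w\in\af.
\end{equation}
\end{lemma}
\begin{proof}
The four maps $\pm x$, $\pm1/x$ satisfy \eqref{eq-balanced}, even for $w\in\gf$. For nine maps, take the compositions $\alpha\circ\beta$ with
$$\alpha\in\Big\{x+1,\ x-1,\ -\frac x2\Big\},\qquad\beta\in\Big\{\frac{x-1}{x+1},\ \frac1{2x-1},\ \frac x{x-2}\Big\}.$$
Indeed, $\sum_\alpha\alpha^*$ sends $1$ to $0$ and $x$ to $3x$. The three fields $\beta^*x$ are $(x^2-1)/2$, $(1-2x)/2$ and $(2x-x^2)/2$, and their sum is $0$.

Relation \eqref{eq-balanced} is preserved if we compose all maps of a family on the right with one M\"obius map, or on the left with one affine map. So in each case we get maps $\gamma_0=\id,\gamma_1,\ldots$ which satisfy it. After conjugating by a suitable translation in $\Aff$, they are elementary near $0$ and take distinct values at $0$.

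Give the marked elements translations in $\Aff$ sending $B$ to disjoint discs. To a family whose marked element has the translation $T_0$, give the maps $T_0(N\gamma_j(x/N))$, where $N$ is a large power of $2$. Their images have bounded diameter and lie near the points $T_0(N\gamma_j(0))$. Choosing $N$ larger and larger for the successive families makes all images disjoint. Finally, compose everything with a small dilation.
\end{proof}

\section{Self-correcting words in one variable}\label{sec-words}
The aim of this section is Proposition \ref{prop-words}. It says that a fixed finite set of maps, each known only up to a small error, can be composed so as to produce any piecewise elementary map with a much smaller error.

\subsection{Letters and words}
A \textit{letter} $s$ is one of the following maps, with its domain $U_s$. Put $\Delta=D(0,1000)$, $\iota_0(x)=2^{-11}x-1$ and $\iota_1(x)=2^{-11}x+1$.
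\begin{itemize}
\item The \textit{affine letters} $x\pm1$ and $a^{\pm1}x$ with $a\in\{i,2,3\}$, on $D(0,100)$.
\item The letters $\Psi$, $\Psi^{-1}$ and $\Phi$, on $D(0,1/2)$. The affine letters and $\Psi^{\pm1}$ form the set $M$ of \textit{M\"obius letters}.
\item For each letter $s$ listed so far, the \textit{conditional letter} $c_s$. It is the identity on $\iota_0(\Delta)$ and it is $\iota_1\circ s\circ\iota_1^{-1}$ on $\iota_1(U_s)$.
\end{itemize}
A \textit{word} $w$ is a finite sequence of letters $s_1,\ldots,s_n$. Put $h_0=\id$ and $h_j=s_j\circ\cdots\circ s_1$. The word is \textit{admissible} on a compact set $C$ if $h_{j-1}(C)\subset U_{s_j}$ for all $j$, and its \textit{value} is then $h_n$. A \textit{relator} is a word with value $\id$.

Let $\Vc=\oplus_sH^\infty(U_s)$. As in \eqref{eq-L}, the \textit{error} of $w$ is the operator
$$E_w(e)=\sum_jh_{j-1}^*e_{s_j},\qquad e\in\Vc.$$
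If $w$ has value $g$, then the word $w$ followed by $w'$ has error $E_w+g^*E_{w'}$. For $u\in\gf$ put $(\delta u)_s=u-s^*u$. Then $E_w(\delta u)=u-g^*u$.

We call $G$ \textit{piecewise elementary} if its domain is a finite union of compact sets $C_j$ on each of which $G$ is elementary, the $C_j$ lie in pairwise disjoint closed discs contained in $D(0,50)$, and so do the $G(C_j)$.

\begin{proposition}\label{prop-words}
Let $\theta>0$ and let finitely many piecewise elementary maps be given. There are an arbitrarily small $\rho=2^{-a}$ and a bounded linear map $u\colon\Vc\to\af$ with the following property. For each of the given maps $G$, with domain $C$, there is a word $w$, admissible on $\rho C$ and with value $\rho\circ G\circ\rho^{-1}$, such that for all $e\in\Vc$
$$\sup_C\big|\rho^*E_w(e)-\big(u(e)-G^*u(e)\big)\big|\leq\theta\|e\|.$$
\end{proposition}

We first ignore errors and check that the letters can spell what we need.

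\begin{lemma}\label{le-spell}
\begin{itemize}
\item[1)] Let $g$ be elementary on $C$, with $C\cup g(C)\subset D(0,50)$. Then $g$ is the value of an admissible word without conditional letters. If $g$ is an elementary M\"obius map, M\"obius letters suffice.
\item[2)] Every piecewise elementary map is the value of an admissible word.
\item[3)] Let $s\in M$. Let $C$ be any closed disc if $s$ is affine, and $C=\overline D(0,3/4)$ otherwise. For small $\rho=2^{-a}$, the map $\rho\circ s\circ\rho^{-1}$ is the value of a word in M\"obius letters, admissible on $\rho C$. The partial compositions $h_j$ stay in fixed compact subsets of the domains, and $\sum_j\sup_C|(h_j\circ\rho)'|^2\to0$ as $\rho\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\upsilon\in\Ub\cap[1,3)$. We can order the factors $2^{\pm1}$ and $3^{\pm1}$ of $\upsilon^{\pm1}$ so that all partial products lie in $[1/3,3]$. So $x\pm\upsilon=\upsilon(x/\upsilon\pm1)$ is the value of a word which is admissible on $\overline D(0,10)$ and whose partial compositions have derivatives bounded by $3$.

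3) Dilations commute with $\rho$, so one letter suffices. For $\Psi^{\pm1}$ we use $\rho\circ\Psi^{\pm1}\circ\rho^{-1}=\Psi^{\pm1/\rho}$, and the sum is $O(\rho)$. For $x\pm1$ we must translate by $\pm2^{-a}$. Choose $l$ with $\upsilon=3^l2^{-a}\in[1,3)$. By B\'ezout's identity, $2^{-a}=b\upsilon+c$ with integers $b,c=O(2^a)$. We order these translations so that the partial sums stay in $[-3,3]$. The resulting word has $O(a2^a)$ letters, and the sum is $O(a2^{-a})$.

1) The same identity, and its analogue for $3^{-l}$, show that every element of $\Zb[1/6]$ is an integer combination of elements of $\Ub\cap[1,3)$. Hence every translation by a small element of $R$ can be spelled on a small set. To spell $ax+b$, we halve $j$ times with $j$ large, multiply by $a$, translate by $2^{-j}b$, and double $j$ times. For the other maps, note that $\Phi^{-1}(x)=-i\Phi(ix)$ and that, for $n=2^j$,
\begin{equation}\label{eq-repeat}
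\Psi^{\pm1}=(n\circ\Psi^{\pm1}\circ n^{-1})^n,\qquad\Phi^{\pm1}=(n\circ\Phi^{\pm1}\circ n^{-1})^{n^2}.
\end{equation}
For $n$ large, the non-affine letters in \eqref{eq-repeat} are applied inside $D(0,1/2)$. It remains to spell the affine maps between them, as above.

2) Move the sets $C_j$ one at a time to small unused discs, and then one at a time to their final positions. So it is enough to apply an elementary map $g$ to one set $C$ while the union $C'$ of the others is fixed. By Lemma \ref{le-approx}, there is an elementary $\psi$ sending $C$ into $\iota_1(\Db)$ and $C'$ into $\iota_0(\Db)$. Let $\widetilde\psi$ do the same for $g(C)$ and $C'$.

Apply $\psi$. Spell $\iota_1^{-1}\widetilde\psi g\psi^{-1}\iota_1$ by 1) and replace each letter $s$ by $c_s$. This applies $\widetilde\psi g\psi^{-1}$ to $\psi(C)$ and fixes $\psi(C')$. In the same way, using $x\mapsto-x$ to exchange the two discs, apply $\widetilde\psi\psi^{-1}$ to $\psi(C')$. Finish with $\widetilde\psi^{-1}$.
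\end{proof}

\subsection{Correction of the M\"obius letters}
We start with errors in the finite dimensional space $\gf^M$, which can be removed exactly. Call a word in M\"obius letters \textit{loose} on $C$ if $\Psi^{\pm1}$ is only applied inside $D(0,3/4)$, with no restriction on the affine letters.

\begin{lemma}\label{le-exact}
There is a linear map $u\colon\gf^M\to\gf$ such that each $s\in M$ is the value of a word $w$, loose on $\overline{U_s}$, with $E_w(e)=u(e)-s^*u(e)$ for all $e\in\gf^M$.
\end{lemma}
\begin{proof}
Put $B=\overline D(0,100)$. Let $\gf_R$ be the $R$-module with basis $1,x,x^2$. Pull-back by any M\"obius letter preserves it. Let $\Nc\subset\mathrm{Hom}_R(\gf_R^M,\gf_R)$ be the set of errors of the relators which are loose on $B$. It is stable under addition.

Call $\gamma$ \textit{inner} if $\gamma(B)\subset B$ and there is a loose relator on $B$ which has $\gamma$ as a partial composition. This holds for the maps of $B$ into itself that we use below, since they only involve $\Psi$ near $0$, where it can be undone. Let $\Lambda\subset\mathrm{End}(\gf_R)$ be the set of finite sums of operators $\gamma^*$ with $\gamma$ inner. It contains $1$ and is stable under sums and products.

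\smallskip\noindent\textit{Step 1: $\Lambda=\mathrm{End}(\gf_R)$.}
Let $b$ and then $n$ be large powers of $2$. The maps $\pm(x+b)/n$ and $\pm1/(n(x+b))$ are inner, because $1/(x+b)=(1-\Psi(x/b))/b$. The four pull-backs add up to $0$. So if $A$ is the pull-back by $(x+b)/n$, both $A$ and $-A$ belong to $\Lambda$. The identity $(A-n)(A-1)(nA-1)=0$ then gives $-n\in\Lambda$. Hence $-1\in\Lambda$, and $\Lambda$ is a ring.

Pull-back by the dilation $a$ is $D_a=\mathrm{diag}(a^{-1},1,a)$. The operator $\Pi=D_{1/3}(1-D_{-1})(2-D_{1/2})$ is the projection onto the line of $x^2$. Multiplying it by $D_{1/2}$, $D_{1/3}$ and $D_i$ gives $R\Pi\subset\Lambda$. The pull-backs of $x^2$ by $(x+b)/2$, for $b=0,\pm1$, generate $\gf_R$. The coefficient of $x^2$ in $(\Psi^t/2)^*(w_0+w_1x+w_2x^2)$ is $2t^2w_0+tw_1+w_2/2$. For $t=0,\pm2^{-j}$, with $j$ large, these linear forms generate the dual of $\gf_R$. So the products $\gamma^*(r\Pi)\gamma'^*$, with $r\in R$, generate $\mathrm{End}(\gf_R)$.

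\smallskip\noindent\textit{Step 2: $\Nc$ is a left $\Lambda$-module.}
Write $-1=\sum_j\gamma_j^*$ with $\gamma_j$ inner. Let $c'$ be a relator having every $\gamma_j$ as a partial composition. Given a relator $c$, insert the relator $cc'$ into $c'$ once for each $j$, at a time when the partial composition is $\gamma_j$. The result is loose on $B$, and its error is
$$E_{c'}+\sum_j\gamma_j^*(E_c+E_{c'})=-E_c.$$
So $\Nc$ is a group. Inserting $c$ at the time $\gamma$ and subtracting $E_{c'}$, for a relator $c'$ passing through $\gamma$, shows in the same way that $\gamma^*E_c\in\Nc$.

The same argument applies to a relator $c$ which is only loose near $0$, if $\gamma$ is a small dilation. As $\gamma^*$ is invertible in $\Lambda$, we get $E_c\in\Nc$ for these relators too. By Step 1, $\Nc$ consists of all maps whose three coordinates lie in a certain $R$-module $\Fc$ of linear forms on $\gf_R^M$.

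\smallskip\noindent\textit{Step 3: rigidity.}
Let $\mathbf k$ be a residue field of $R$, so that $2$ and $3$ are invertible in $\mathbf k$. We claim that an element $e\in\gf_{\mathbf k}^M$ killed by $\Fc$ is a coboundary. Two words with the same value in the relations below have the same error at $e$. We denote it by $e(\cdot)$, so that $e(g\circ h)=e(h)+h^*e(g)$.

Subtracting a coboundary, we may assume that $e(-1)$ is a multiple of $x$. Then $(-1)^2=1$ gives $e(-1)=0$. Since dilations commute with $-1$, we get $e(a)=\ell_ax$ for $a=i,2,3$. The relation $i^2=-1$ gives $\ell_i=0$.

Let $T=x+1$ and $e(T)=w=w_0+w_1x+w_2x^2$. The relation $2\circ T=T^2\circ2$ reads
$$\ell_2+w(x)=\tfrac12\big(w(2x)+w(2x+1)\big),$$
so $w_2=w_1=\ell_2=0$. Similarly, $3\circ T=T^3\circ3$ gives $\ell_3=0$. Subtracting a multiple of $\delta x$, we get $w_0=0$. Thus $e$ vanishes on the affine letters.

Now let $w=e(\Psi)$. The relation $\Psi(x+\frac13)=\frac14+\frac34\Psi(\frac34x)$ gives $w(x+\frac13)=\frac43w(\frac34x)$, hence $w_2=0$ and $w_1=w_0$. The constant terms in the relation $\Psi\circ2=2\circ\Psi^2$ give $w_0/2=2w_0$. So $e(\Psi)=0$, and then $e(\Psi^{-1})=0$. This proves the claim.

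A field in $\gf_{\mathbf k}$ which is fixed by $-1$ and by $T$ vanishes. So $\delta\colon\gf_R\to\gf_R^M$ is injective modulo every maximal ideal, and it has an $R$-linear left inverse $u$. By the claim and Nakayama's lemma, $\Fc$ is the module of all linear forms vanishing on coboundaries. The map $e\mapsto(\delta u(e))_s-e_s$ vanishes on coboundaries, so it is the error of a loose relator $c$. The word $c$ followed by $s$ is the one we want.
\end{proof}

\begin{lemma}\label{le-mobius}
There is $\rho_0=2^{-a}<1$ and, for each $s\in M$, a word $w_s$ in M\"obius letters, admissible on $\rho_0\overline{U_s}$ and with value $\rho_0\circ s\circ\rho_0^{-1}$, with the following property. The operator $e\mapsto(\rho_0^*E_{w_s}(e))_{s\in M}$ maps $\gf^M$ into $\delta\gf$, and it has norm less than $1$ on the quotient of $\oplus_{s\in M}H^\infty(U_s)$ by $\gf^M$.
\end{lemma}
\begin{proof}
Take the words of Lemma \ref{le-exact}, and replace each of their letters by the word of Lemma \ref{le-spell} 3). For the affine letters, take $C$ so large that its interior contains all the sets to which they are applied. The operator is then a composition of two operators. The first preserves fields in $\gf$. The second is bounded, independent of $\rho$, and maps $\gf^M$ into $\delta\gf$.

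For a M\"obius map $h$ we have $(h^*e)'''=(h')^2\,e'''\circ h$. By Cauchy's estimates, the norm of the first operator modulo $\gf^M$ is therefore at most a constant times the sums in Lemma \ref{le-spell} 3). These tend to $0$ with $\rho$.
\end{proof}

\subsection{Correction of the remaining letters}
We consider two cases.
\begin{itemize}
\item[(I)] We use M\"obius letters and $\Phi$, and only $\Phi$ carries an error.
\item[(II)] We use all letters, and only the conditional letters carry errors.
\end{itemize}
By Lemma \ref{le-spell} 1), we may insert in our words, at no cost, any elementary M\"obius map in case (I) and any elementary map in case (II). We call these maps \textit{free}.

An operator $E$ is \textit{attainable for $g$ on $C$} if it is a limit of errors of words with value $g$ on $C$. The limit is in operator norm, for the supremum norm on $C$. If $E$ is attainable for $g$ on $C$ and $E'$ is attainable for $g'$ on $g(C)$, then $E+g^*E'$ is attainable for $g'\circ g$. The next lemma says that whatever a relator measures can be fed back anywhere.

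\begin{lemma}\label{le-feedback}
Let $E$ be attainable for the identity on a neighborhood of $b\in\Cb$. Let $j\geq0$ and let $C$ be compact. Then $e\mapsto E(e)^{(j)}(b)\,w$ is attainable for the identity on $C$, for every $w\in\gf$ in case (I) and for every polynomial $w$ in case (II).
\end{lemma}
\begin{proof}
The operators attainable for the identity on $C$ form a closed set, stable under addition. Derivatives at $b$ are limits of linear combinations of values at points of $R$. So we may assume that $j=0$ and $b\in R$, provided that we treat all complex multiples.

Let $\psi$ be free on $C$. For a large integer $N$, let $\kappa_1,\ldots,\kappa_4$ be the maps $x+N$, $-(x+N)$ and $\pm1/(x+N)$. For small $\alpha,\alpha'\in\Ub$, put
$$k_1=b+\alpha'\kappa_1\circ\psi,\qquad k_l=b+\alpha\kappa_l\circ\psi\quad(l=2,3,4).$$
These maps and their inverses are free, so $\sum_lk_l^*E$ is attainable for the identity on $C$. Expand $E(e)$ at $b$ and use that $\sum\kappa_l^*$ vanishes on $\af$. We find
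$$\sum_lk_l^*E(e)=\Big(\frac1{\alpha'}-\frac1\alpha\Big)\frac{E(e)(b)}{\psi'}+O\big((|\alpha|+|\alpha'|)\|e\|\big).$$
Since $\Ub$ is dense in both axes, $1/\alpha'-1/\alpha$ can approach any real or imaginary number while $\alpha,\alpha'\to0$. So the conclusion holds for every $w$ in the closed complex span of the functions $1/\psi'$.

In case (I), the choice $\psi=\Psi^t$ with $t$ small gives $(1+tx)^2$, and these span $\gf$. In case (II), by Lemma \ref{le-approx}, $\psi$ can approximate the flow at a small time $t$ of any polynomial field $X$. Then $(1-1/\psi')/t$ is close to $X'$.
\end{proof}

\begin{lemma}\label{le-phi}
In case (I), the operator $0$ is attainable for $\Phi$ on $\overline{U_\Phi}$.
\end{lemma}
\begin{proof}
Let $e=\sum e_jx^j$ be the error of $\Phi$. The relator $i^{-1}\circ\Phi\circ i\circ\Phi$ has error
$$e+\Phi^*i^*e=(1-i)e_0+2e_1x+\big((1+i)e_2-\tfrac32ie_0\big)x^2+O(x^3),$$
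which determines $e_0$, $e_1$ and $e_2$. By Lemma \ref{le-feedback}, the operator $e\mapsto e-e_0-e_1x-e_2x^2$ is attainable for $\Phi$ on $\overline D(0,1/4)$.

Use such words in \eqref{eq-repeat}. Each of the $n^2$ factors has error $n^{-2}(e_3x^3+O(\|e\|/n))$, and the field $x^3$ is invariant under $\Phi^t$. So $e\mapsto e_3x^3$ is attainable for $\Phi$ on every compact set on which $x^2\notin(-\infty,-1]$.

It remains to measure $e_3$. Let $J=i/x$. In the coordinate $z=x^{-2}$, the map $J\circ\Phi$ is $z\mapsto-1/(z+1)$, which has order $3$. Hence $\pm(J\circ\Phi)^3=\id$ near any point where $z$ is not real. As $x^3\partial_x=-2\partial_z$, the operator
$$e\mapsto-2e_3\big(1+(z+1)^2+z^2\big)\partial_z$$
is attainable for the identity there. By Lemma \ref{le-feedback}, the operators $e\mapsto\pm e_3x$ are attainable for the identity on any compact set. Insert the one with the plus sign before $\Phi$ and the other after $\Phi$. Since $\Phi^*x=x+x^3$, the total error is $e_3(x+x^3-\Phi^*x)=0$.
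\end{proof}

\begin{lemma}\label{le-cond}
In case (II), the operator $0$ is attainable for every piecewise elementary map. In particular, it is attainable for each $c_s$ on the closure of its domain.
\end{lemma}
\begin{proof}
By Lemma \ref{le-spell} 2), it is enough to treat a letter $c_s$ on a compact subset $C_0\cup C_1$ of its domain, where $C_0$ and $C_1$ are closed discs centered at $-1$ and $1$. Let $e^0$ and $e^1$ be the errors of $c_s$ on the two components of its domain.

Near each center, $c_s$ followed by a free map is a relator, with error $e^0$ or $e^1$. On $C_j$, the Taylor polynomials of $e^j$ at the center converge to $e^j$, uniformly for $\|e\|\leq1$. By Runge's theorem, a function equal to a polynomial on one of the two discs and to $0$ on the other is a limit of polynomials. So, by Lemma \ref{le-feedback}, the operator equal to $-e^j$ on $C_j$, for $j=0,1$, is attainable for the identity on $C_0\cup C_1$. It suffices to follow it by $c_s$.
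\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-words}]
For every letter $s$ we choose a word $w_s$, admissible on $\rho_0\overline{U_s}$ and with value $\rho_0\circ s\circ\rho_0^{-1}$. For $s\in M$ we use Lemma \ref{le-mobius}. For $\Phi$ and for the conditional letters we use Lemmas \ref{le-phi} and \ref{le-cond}, conjugated by the free dilation $\rho_0$, with errors of norm less than $1$ in cases (I) and (II) respectively. Define $\Lc\colon\Vc\to\Vc$ by $(\Lc e)_s=\rho_0^*E_{w_s}(e)$. Then $\Lc(\delta u)=\delta(\rho_0^*u)$ for $u\in\gf$.

Let $\Vc_1$ be the space of errors carried by the conditional letters, and $\Vc_2$ the space of errors carried by these letters and $\Phi$. We have a chain of closed invariant subspaces
$$\delta\af\ \subset\ \delta\gf\ \subset\ \delta\gf+\Vc_1\ \subset\ \delta\gf+\Vc_2\ \subset\ \gf^M+\Vc_2\ \subset\ \Vc.$$
On the five successive quotients, $\Lc$ has spectral radius equal to $\rho_0$, less than $1$, less than $1$, equal to $0$, and less than $1$. So its spectral radius on $\Vc/\delta\af$ is less than $1$. As $\delta\af$ has finite dimension, there are bounded linear maps $u_n\colon\Vc\to\af$ with $\|\Lc^n-\delta u_n\|\to0$.

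Spell $G$ by a word $w$, using Lemma \ref{le-spell} 2), and apply the substitution $s\mapsto w_s$ to it $n$ times. With $\rho=\rho_0^n$, the new word is admissible on $\rho C$ and has value $\rho\circ G\circ\rho^{-1}$. Its error, pulled back by $\rho$, is
$$E_w(\Lc^ne)=u_n(e)-G^*u_n(e)+o(1)\|e\|.$$
It remains to take $n$ large.
\end{proof}

\section{An attracting fixed point of renormalization}\label{sec-renorm}
We construct a system $H$, then a system $K$ which simulates $H$, and finally a simulation of $K$ by $H$. The order matters: $H$ depends on nothing, $K$ depends only on $H$, and all later choices are stored in the charts of the last simulation.

\subsection{The system $H$}
We take $O=\Delta$ and $O^*=\Delta^*:=D(0,2000)$. Fix a finite alphabet, containing a symbol for each letter, a symbol $\mathsf{end}$, a symbol $1$, and the auxiliary symbols needed by the routine below. To each symbol $a$ attach $p_a\in\Aff$, so that the discs $p_a(\overline\Delta)$ are pairwise disjoint and contained in $\Db$. For a string, put $[a_1\cdots a_l]=p_{a_1}\circ\cdots\circ p_{a_l}$.

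We view a coordinate equal to $[a_1\cdots a_l](\xi)$, where $|\xi|\leq1$, as a stack with top symbol $a_1$ lying over the datum $\xi$. \textit{Pushing} $a$ is one piece, with map $p_a$ on $\Delta$. \textit{Popping} is a state with one piece $p_a^{-1}$ on $p_a(\Delta)$ for each $a$, whose target may depend on $a$. Thus any finite automaton with two stacks is realized by a system, as in \cite{moore}. In particular this holds for any Turing machine, the two stacks being the two halves of the tape. We always use delimiters, so that no datum is ever popped.

A \textit{table} $\mathsf T$ is a string which encodes three positive integers $m,a,a'$ in unary and a finite list of pairs $(\mu,w_\mu)$. Here the $\mu$ are distinct delimited strings of the same length, called \textit{names}, and the $w_\mu$ are words. Let $\mathsf d$ and $\mathsf h$ be the letters $2x$ and $x/2$, and put
$$\Theta=\mathsf d^a\ \mathsf{end}\ 1^m\ \mathsf T.$$
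The system $H$ has the following parts.
\begin{itemize}
\item[(H1)] A state $r_x$ which pops a symbol from $y$. If it is a letter $s$, the next state applies $s$ to $x$, with one piece for each component of $U_s$, and returns to $r_x$. If it is $\mathsf{end}$, the routine (H2) starts.
\item[(H2)] A routine which, started from $([\mu](\xi),[1^m\mathsf T](\eta))$ with $\mu$ a name in $\mathsf T$, does three things. It moves $\mu$ to the $y$-stack. It then deletes the $m$ symbols $1$ one at a time; each time it lifts $\mu$ onto the $x$-stack, deletes one symbol, puts $\mu$ back and halves $x$. Finally, using only pushes and pops, it reaches
$$\big([\mathsf d^m\,\mathsf h^{a'}\,w_\mu\,\Theta](2^{-m}\xi),\ \eta\big)$$
and passes to the state $r_y$.
\item[(H3)] The state $r_y$ and a second routine, obtained from (H1) and (H2) by exchanging $x$ and $y$.
\item[(H4)] Two more states $s_1$ and $s_2$, with a piece $(x/2,y)$ from $s_1$ to $s_2$ and a piece $(x,y/2)$ from $s_2$ to $s_1$, both on $\Delta\times\Delta$.
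\end{itemize}
The last part of (H2) only looks up an entry and copies strings. So it is performed, for all tables, by one fixed Turing machine running in polynomial time. Hence $H$ is a fixed finite system.

Each $U_\pi$ is a disc. We choose slightly larger discs $U_\pi^+$, with disjoint closures for pieces with the same source, such that $g_\pi$ is elementary on $\overline{U_\pi^+}$ and both $U_\pi^+$ and $g_\pi(U_\pi^+)$ are relatively compact in $\Delta^*$.

\subsection{Cancellation of idle errors}
\begin{proposition}\label{prop-K}
There are a system $K$, with $O=D(0,2)$ and $O^*=D(0,3)$, and a simulation of $H$ by $K$, with operator $L_2$, having the following properties.
\begin{itemize}
\item[1)] Along every path of $K$, $x$-pieces and $y$-pieces alternate. Each $g_\pi$ is elementary. For each source, the sets $\overline{U_\pi}$ lie in disjoint closed discs in $\Db$. So do the sets $g_\pi(\overline{U_\pi})$, for each source and each target.
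\item[2)] All charts take values in the space of a single state $F$, which is a source of $x$-pieces. The images of $\overline{\Delta^*}\times\overline{\Delta^*}$ under these charts are pairwise disjoint.
\item[3)] If $v$ is idle-affine, then $L_2v=\delta u(v)$ for a gauge $u(v)$ which is bounded and linear in $v$.
\end{itemize}
\end{proposition}
\begin{proof}
The coordinate $x$ will walk along a graph, and $y$ will make it cross each edge nine times forwards and eight times backwards.

\smallskip\noindent\textit{The graph.}
Edges carry \textit{tokens}. There is a neutral token $\nu$, there are tokens $\pi$, $\overline\pi$ and $!\pi$ for each piece $\pi$ of $H$, and there is a token $?q$ for each state $q$. Each state of $H$ is a vertex. Each piece $\pi$ from $q$ to $q'$ gives a directed path from $q$ to $q'$, with successive tokens
$$\begin{array}{ll}
(\nu,\pi)^{24}&\text{if }\pi\text{ is an }x\text{-piece},\\[2pt]
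(\nu,?q,!\pi)^{24}\,(\nu,\pi,\nu,\overline\pi)^{24}\,(\nu,\pi)&\text{if }\pi\text{ is a }y\text{-piece}.
\end{array}$$
The paths of $y$-pieces with the same source share their first two edges. Apart from this, paths only meet at the states.

Each vertex of a path, other than the initial one, has a \textit{type}: the pair of tokens of the edges before and after it. For the final vertex, the second token is $\nu$ by convention. In a given path, each type which occurs does so at least $24$ times, and at most one of its vertices is a state or is shared with another path. Every integer $\geq24$ is a sum of $4$'s and $9$'s. So we can split the vertices of each type of each path into families of size $4$ or $9$. We mark the states, the shared vertices, and one vertex in each family which contains none of these. Lemma \ref{le-frames} gives maps $h_a$ on $\overline{\Delta^*}$, indexed by the vertices.

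The same lemma gives maps $k_0,\ldots,k_{16}$ on $\overline{\Delta^*}$, with disjoint images and $k_0\in\Aff$, such that
\begin{equation}\label{eq-k}
\sum_{t\text{ even}}k_t^*w=\sum_{t\text{ odd}}k_t^*w=0\qquad(w\in\af).
\end{equation}

\smallskip\noindent\textit{The pieces.}
The states of $K$ are $F$, the $F_\pi$, and $A_\kappa$, $A'_\kappa$, $B_\kappa$ for each token $\kappa$ in use. Put $F^\kappa=F_\pi$ if $\kappa={!\pi}$, and $F^\kappa=F$ otherwise.

Consider an edge from $a$ to $b$ with token $\kappa$. Put $(g,U)=(g_\pi,U_\pi^+)$ if it is the first edge of the path of an $x$-piece $\pi$, and $(g,U)=(\id,\Delta^*)$ otherwise. The edge gives two $x$-pieces:
\begin{itemize}
\item a \textit{forward} piece from $F^\kappa$ to $A_\kappa$, equal to $h_b\circ g\circ h_a^{-1}$ on $h_a(U)$;
\item a \textit{backward} piece from $B_\kappa$ to $A'_\kappa$, equal to its inverse on $h_b(g(U))$.
\end{itemize}
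Each token $\kappa$ gives the following $y$-pieces.
\begin{itemize}
\item For $0\leq t\leq15$, the map $k_{t+1}\circ k_t^{-1}$ on $k_t(\Delta^*)$. It goes from $A_\kappa$ to $B_\kappa$ if $t$ is even, and from $A'_\kappa$ to $F^\kappa$ if $t$ is odd.
\item A \textit{closing} piece $k_0\circ g\circ k_{16}^{-1}$ on $k_{16}(U)$, from $A_\kappa$ to $F$. For a $y$-piece $\pi$, we take $(g,U)=(g_\pi,U_\pi^+)$ if $\kappa=\pi$ and $(g,U)=(g_\pi^{-1},g_\pi(U_\pi^+))$ if $\kappa=\overline\pi$. Otherwise $(g,U)=(\id,\Delta^*)$.
\end{itemize}
There is one exception. The token $?q$ has one closing piece for each piece $\pi$ with source $q$. It has $(g,U)=(\id,U_\pi^+)$ and its target is $F_\pi$.

Two edges with the same token never have the same end. Two edges starting at the same vertex are distinguished by the discs $U_\pi^+$ or by the states $F_\pi$. This shows that $K$ is a system and that 1) holds.

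\smallskip\noindent\textit{The simulation.}
The chart of a state $q$ of $H$ is $(\xi,\eta)\mapsto(h_q(\xi),k_0(\eta))\in X_F$, which gives 2). Suppose that $K$ is in the state $F^\kappa$, with $x$ at the start $a$ of an edge and $y$ in the frame $k_0$. It then performs a \textit{round}. The forward piece is used while $y$ is in the frames $k_0,k_2,\ldots,k_{16}$, and the backward piece while $y$ is in the frames $k_1,k_3,\ldots,k_{15}$. The closing piece ends the round, with $x$ at the end $b$ of the edge and $y$ back in the frame $k_0$. The successive rounds along the path of $\pi$ compose to $H_\pi$, read in the charts.

\smallskip\noindent\textit{The errors.}
Let $v$ be idle-affine. During a round, the nine uses of the forward piece occur at the same value of $x$. Their errors are affine fields in $y$, pulled back by the $k_t$ with $t$ even. They cancel by \eqref{eq-k}. The same holds for the backward piece. So $L_2v$ has no $y$-component.

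The $y$-pieces with source $A'_\kappa$ are used while $x$ is at $a$, and those with source $A_\kappa$ while $x$ is at $b$. So the round contributes $h_a^*\alpha+h_b^*\beta$, pulled back by the maps already applied to the data. Here $\alpha$ and $\beta$ are affine fields in $x$ whose coefficients are functions of the current $y$-datum. Within one path they depend only on the token.

Let $a_0=q,a_1,\ldots,a_n=q'$ be the path of $\pi$. For $1\leq j\leq n$, group the term $\beta$ of the round ending at $a_j$ with the term $\alpha$ of the round starting at $a_j$. For $j=n$, add and subtract the term $\alpha$ of a neutral round. For all vertices of a given type, the $x$-datum is the same function of $(\xi,\eta)$, and so are the $y$-data of the two adjacent rounds. Hence the grouped terms of one type are the pull-backs of a single affine field by the corresponding maps $h_{a_j}$. They cancel by \eqref{eq-balanced}. Two terms remain:
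$$(L_2v)_\pi=u_q-H_\pi^*u_{q'},\qquad u_q=(h_q^*\alpha_\nu,0),$$
where $\alpha_\nu$ is the term $\alpha$ of the neutral token. It does not depend on $\pi$, and it is bounded on $\Delta^*\times\Delta^*$. This proves 3).
\end{proof}

\subsection{Correction of active errors}
\begin{proposition}\label{prop-HK}
For every $\theta>0$ there is a simulation of $K$ by $H$, with operator $L_1$, and a decomposition
$$L_1v+\delta\mathsf U(v)=\mathsf a(v)+\mathsf p(v)+\mathsf r(v),$$
in which all terms are bounded and linear in $v$, with the following properties. The error $\mathsf a(v)$ is idle-affine, $\mathsf p(v)$ is a product, and $\|\mathsf r(v)\|\leq\theta\|v\|$. If $v$ is a product, then $\mathsf r(v)$ is a product and $\|\mathsf p(v)\|\leq\theta\|v\|$.
\end{proposition}
\begin{proof}
Give a name to each state of $K$. We choose, in this order, a small $\tau=2^{-b}\leq1/4$, then $\rho$ and the words, and finally a large integer $m$.

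Put $\sigma_\mu(\xi)=[\mu](\tau\xi)$. For a state $\mu$ of $K$, define $G_\mu=\sigma_{\mu'}\circ g_\pi$ on $\overline{U_\pi}$, where $\pi$ runs over the pieces with source $\mu$ and $\mu'$ is the target of $\pi$. By Proposition \ref{prop-K} 1), $G_\mu$ is piecewise elementary. Proposition \ref{prop-words}, applied with $\theta/4$, gives $\rho=2^{-a}<\tau$, words $w_\mu$ and a map $u$. Let $\mathsf T$ be the table with these words and the integers $m$, $a$ and $a'=a-b$.

If $\mu$ is a source of $x$-pieces, its chart is
$$\phi_\mu(\xi,\eta)=\big(\rho\xi,\ [w_\mu\Theta](2^{-m}\tau\eta)\big)\in X_{r_x}.$$
For the other states, exchange $x$ and $y$. By symmetry, we only treat an $x$-piece $\pi$ from $\mu$ to $\mu'$. Put $\xi'=g_\pi(\xi)$. The orbit of $\phi_\mu(\xi,\eta)$ under $H$ has two phases.

In the \textit{word phase}, $H$ executes $w_\mu$ and arrives at
$$\big(\rho\,\sigma_{\mu'}(\xi'),\ [\Theta](2^{-m}\tau\eta)\big).$$
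In the \textit{transfer phase}, it doubles $x$ a total of $a$ times, runs (H2), and executes $\mathsf d^m\mathsf h^{a'}$ on $y$. It arrives at $\phi_{\mu'}(\xi',\eta)$. So we have a simulation. The transfer phase depends only on $\mu'$, it is defined for $|\xi'|,|\eta|\leq3$, and all its maps are affine.

\smallskip\noindent\textit{Errors of the transfer phase.}
Let $t_{\mu'}=(t^x_{\mu'},t^y_{\mu'})$ be the sum of the terms of \eqref{eq-L} coming from this phase, written in the coordinates $(\xi',\eta)$. Let $h_j=(h^x_j,h^y_j)$ be the corresponding partial compositions. They stay in fixed compact subsets of the domains, so Cauchy's estimates give
$$|\partial^2_{\xi'}t^x_{\mu'}|\leq C\|v\|\sum_j|(h_j^x)'|,\qquad|\partial^2_\eta t^y_{\mu'}|\leq C\|v\|\sum_j|(h_j^y)'|,$$
where $C$ depends only on $H$.

During the doublings of $x$ and the first two parts of (H2), the numbers $|(h_j^x)'|$ are bounded by two geometric progressions with largest term $\tau$. Each term is repeated a number of times which depends only on $H$ and on the length of the names. Afterwards, $|(h_j^x)'|\leq2^{-m}\tau$. Similarly, $|(h_j^y)'|\leq2^{-m}\tau$ until the final doublings and halvings of $y$, which contribute $O(\tau)$. For fixed words, the total number of steps is polynomial in $m$. So both sums are at most $C'\tau+o(1)$ as $m\to\infty$, where $C'$ depends only on $H$ and $K$.

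\smallskip\noindent\textit{Errors of the word phase.}
Let $(W^x,W^y)$ be the sum of the terms coming from this phase. Its number of steps and its maps in $x$ do not depend on $m$, while $|(h_j^y)'|\leq2^{-m}$. Hence, as $m\to\infty$,
\begin{equation}\label{eq-word}
|\partial_\eta W^x|+|\partial_\eta^2W^y|=o(1)\|v\|.
\end{equation}
A letter $s$ is executed by two steps of $H$, a pop and an application of $s$. Let $e_s$ be the sum of the $x$-components of $v$ on these two pieces, with $y$ frozen at the center of its domain. Then $e\in\Vc$ and $\|e\|\leq2\|v\|$. Put $u_x=u(e)\in\af$, and define $u_y$ symmetrically.

If $v$ is a product, the $x$-components of $v$ do not depend on the contents of the $y$-stack. So $W^x=\rho^*E_{w_\mu}(e)$, and Proposition \ref{prop-words} gives
\begin{equation}\label{eq-active}
|W^x-(u_x-G_\mu^*u_x)|\leq\theta\|v\|.
\end{equation}

\smallskip\noindent\textit{The gauge.}
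The field $t^x_{\mu'}$ is large, but it depends only on $\mu'$. So we can pass it on to the next piece, for which $x$ is idle. For a source $\mu$ of $x$-pieces and a source $\mu'$ of $y$-pieces, put
$$\mathsf U_\mu=\big(-u_x,\ t^y_\mu-\sigma_\mu^*u_y\big),\qquad\mathsf U_{\mu'}=\big(t^x_{\mu'}-\sigma_{\mu'}^*u_x,\ -u_y\big).$$
Since $(L_1v)_\pi=W+K_\pi^*t_{\mu'}$, the field $V=(L_1v+\delta\mathsf U)_\pi$ has components
\begin{align*}
V^x&=W^x-(u_x-G_\mu^*u_x),\\
V^y&=W^y+t^y_{\mu'}(g_\pi(\xi),\eta)+t^y_\mu-\sigma_\mu^*u_y+u_y.
\end{align*}
Define
$$\mathsf a_\pi=\big(0,\ V^y(\xi,0)+\eta\,\partial_\eta V^y(\xi,0)\big),\qquad\mathsf p_\pi=\big(V^x(\xi,0),\ 0\big),$$
and let $\mathsf r_\pi$ be the remainder. The field $u_y$ is affine. So, by \eqref{eq-word} and the estimate for the transfer phase,
$$\|\mathsf r(v)\|\leq(C''\tau+o(1))\|v\|,$$
where $C''$ depends only on $H$ and $K$. We choose $\tau$ with $C''\tau<\theta$, and at the end $m$ large.

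If $v$ is a product, then so are $t$, $W$ and $\mathsf U$, hence also $\mathsf r(v)$. In that case \eqref{eq-active} gives $\|\mathsf p(v)\|\leq\theta\|v\|$.
\end{proof}

\subsection{The fixed point}
\begin{theorem}\label{th-fixed}
There are a simulation of $H$ by itself, with operator $L$, and a bounded linear gauge $u(v)$, such that $A=L+\delta u$ has spectral radius less than $1$ on $\Ec(H)$. The charts send $\overline{\Delta^*}\times\overline{\Delta^*}$ to pairwise disjoint subsets of the bidisc $\Db^2\subset X_{r_x}$. All paths have length at least two and end with the same piece $\pi_*$.
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop-HK} with $\theta=1/(4\|L_2\|)$, and compose the two simulations. The last two assertions follow from Proposition \ref{prop-K} 2). The piece $\pi_*$ is the last halving of the transfer phase leading to $F$.

We have $L=L_2L_1$. The operator $L_2$ sends $\delta\mathsf U(v)$ to a coboundary, and by Proposition \ref{prop-K} 3) it does the same with $\mathsf a(v)$. So, for a suitable gauge $u(v)$,
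$$Av=L_2\big(\mathsf p(v)+\mathsf r(v)\big).$$
Products form a closed subspace which is invariant under $A$. The norm of $A$ is at most $1/2$ on this subspace and at most $1/4$ on the quotient.
\end{proof}

We now allow $m\geq0$ additional variables $z\in\Db^m$. Here $m$ is the integer of Theorem \ref{th-local}, unrelated to the one in the table. Consider the perturbations
\begin{equation}\label{eq-ext}
(p,z)\mapsto\big(H_\pi(p)+DH_\pi(p)\,v_\pi(p,z),\ w_\pi(p,z)\big)
\end{equation}
of $(H_\pi,0)$, where $v_\pi$ and $w_\pi$ are bounded and holomorphic on $\Omega_\pi\times\Db^m$. Put $v^0=v(\cdot,0)$. For a small $\kappa>0$, we use the charts
\begin{equation}\label{eq-charts}
(p,z)\mapsto\Big(\phi_q\big(p+u_q(v^0)(p)\big),\ \kappa z+w_{\pi_*}\big(H_{\pi_*}^{-1}\phi_q(p),0\big)\Big).
\end{equation}
Following the paths of Theorem \ref{th-fixed} and reading the result in these charts defines the \textit{renormalization operator} $\Rc$. It is holomorphic near $0$ in the Banach space of pairs $(v,w)$, and $\Rc(0)=0$.

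\begin{proposition}\label{prop-attracting}
If $\kappa$ is small enough, then $0$ is an attracting fixed point of $\Rc$.
\end{proposition}
\begin{proof}
After the first step of a path, $z$ is of the order of the perturbation. So, to first order, only the first piece $\pi_1$ sees the dependence of $v$ on $z$. Also to first order, the final value of $z$ is the term involving $w_{\pi_*}$ in \eqref{eq-charts}, which the chart removes. Therefore the derivative of $\Rc$ at $0$ sends $(v,w)$ to the pair whose component on a piece $\pi$ with source $q$ is
$$\Big((Av^0)_\pi+\phi_q^*\big(v_{\pi_1}(\cdot,\kappa z)-v_{\pi_1}(\cdot,0)\big),\ 0\Big).$$
It acts as $A$ on the invariant subspace of pairs $(v^0,0)$, and it has norm $O(\kappa)$ on the quotient. So its spectral radius is less than $1$.
\end{proof}

\section{Attractors and open questions}\label{sec-final}

\begin{proof}[Proof of Theorem \ref{th-local}]
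By Proposition \ref{prop-attracting}, there is a neighborhood of $0$ in which all iterates $\Rc^n(v,w)$ are defined, stay as small as we wish, and converge to $0$. Let $(v,w)$ belong to it.

By (H4), the perturbation of $H$ defined by $\Rc^n(v,w)$ has an attracting point $z_n$ of period $2$ near the origin of the state $s_1$. It depends holomorphically on $(v,w)$. Let $p_n$ be the image of $z_n$ under the charts \eqref{eq-charts} of the levels $n,n-1,\ldots,1$. These charts conjugate each step at one level to an iterate at the previous level. So $p_n$ is an attracting periodic point of \eqref{eq-ext}.

The points $p_n$, $n\geq1$, are pairwise distinct. Indeed, let $l>n$. At level $n$, the point $z_l$ is represented in the state $r_x$, whereas $z_n$ lies in the state $s_1$. The charts of these two states have disjoint images, and all charts are injective. Since a cycle is finite, \eqref{eq-ext} has infinitely many sinks.

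Now number the states, and identify the space of the $j$-th state with $\Cb^2$ by the translation $(x,y)\mapsto(x+10^4j,y)$. Let $\Oc$ be the union of the domains of the pieces. Then $H$ is a holomorphic map near $\overline\Oc$. Extend it to a small closed bidisc centered at a far away point $a$, as the constant $a$. The union of $\overline\Oc$ and this bidisc is a finite union of products of polynomially convex planar sets, whose first factors lie in disjoint discs. So it is polynomially convex. By the Oka--Weil theorem, we can approximate $H$ on it by a polynomial map $P$. After subtracting a small affine map, we have $P(a)=a$ and $DP(a)=0$.

Take $P=H^v$ on $\Oc$, with $v$ in the above neighborhood for $m=0$. For any $m$, the operator $\Rc$ acts on the pairs $(v,0)$ with $v$ independent of $z$ exactly as it does for $m=0$. So the orbit of $(v,0)$ converges to $0$, and by Proposition \ref{prop-attracting} the same holds, uniformly, for all nearby pairs. The argument above then applies to all large $n$. Thus one map $P$ works for every $m$.
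\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Put $d_0=\deg P+1$ and let $d\geq d_0$. For small $\eta\neq0$, the map
$$(z_1,\ldots,z_k)\mapsto\big(P(z_1,z_2),0,\ldots,0\big)+\eta\,(z_1^d,\ldots,z_k^d)$$
extends to an element of $\Hc_d(\Pb^k)$. Theorem \ref{th-local} applies to all maps in a small connected neighborhood $\Omega$ of it.

For low degrees, write $P=Q_N\circ\cdots\circ Q_1$, where $Q_j\colon\Cb^{m_{j-1}}\to\Cb^{m_j}$ has degree at most $2$ and $m_0=m_N=2$. This is done by computing the monomials of $P$ one at a time. Put $k_0=m_0+\cdots+m_{N-1}$. For $k\geq k_0$, define a map of $\Cb^k$ by
$$F(u_0,\ldots,u_{N-1},t)=\big(Q_N(u_{N-1}),Q_1(u_0),\ldots,Q_{N-1}(u_{N-2}),0\big).$$
Then $F^N$ acts on each block separately. It acts by $P$ on $u_0$ and by $0$ on $t$. On $u_j$, it fixes the point $Q_j\circ\cdots\circ Q_1(a)$, and its differential there is nilpotent because $DP(a)=0$. So, in suitable affine coordinates for the variables other than $u_0$, the map $F^N$ is as close as we wish to $(P,0)$ on $\Oc\times\Db^{k-2}$.

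For any $d\geq2$, the map $F+\eta(z_1^d,\ldots,z_k^d)$ extends to an element of $\Hc_d(\Pb^k)$ for all but finitely many $\eta$, since the resultant of its homogeneous part of degree $d$ is a non-zero polynomial in $\eta$. For small $\eta$, Theorem \ref{th-local} applies to $f^N$ for all $f$ in a connected neighborhood $\Omega$.

In both cases we get holomorphic families of attracting periodic points over $\Omega$. By the implicit function theorem, two of them which lie on the same cycle for one $f$ do so for all $f\in\Omega$. We keep one point on each cycle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-aut}]
For small $\eta\neq0$, apply Theorem \ref{th-local} to the automorphism $(p,z,t)\mapsto(P(p)+\eta z,\eta p,\eta t)$ of $\Cb^2\times\Cb^2\times\Cb^{k-4}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-chaos}]
Let $d=l^2>\deg P$. For small $\eta\neq0$, the map $h(a,b)=P(a,b)+\eta(a^d,b^d)$ has infinitely many sinks in $\Cb^2$. Let $g\colon\Cb^2\to\Cb^2$ be a homogeneous lift of the Latt\`es map $\wp(u)\mapsto\wp(lu)$, and let $\widetilde g$ be the symmetric $d$-linear map with $\widetilde g(x,\ldots,x)=g(x)$.

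In each component $h_i$ of $h$, replace the monomial $a^jb^{j'}$ by the value of $\widetilde g$ at $j$ copies of $y$, $j'$ copies of $z$ and $d-j-j'$ copies of $x$. This defines $G_i(x,y,z)\in\Cb^2$ for $x,y,z\in\Cb^2$. At $x=0$ we have $(G_1,G_2)=\eta(g(y),g(z))$. So $f=[g(x):G_1:G_2]$ is an endomorphism of $\Pb^5$.

The lines $L_{a,b}=\{y=ax,\ z=bx\}$ are pairwise disjoint, and $f$ maps $L_{a,b}$ onto $L_{h(a,b)}$ by the Latt\`es map. In the normal coordinates $(y-ax,z-bx)$, whose size we measure relative to $|x|$, the normal derivative of $f^n$ is
$$Dh^n(a,b)\otimes d^{-n}Dg^n(x).$$

Use the norms $|\cdot|/|x|$ and $|\cdot|/|g^n(x)|$. The cocycle $d^{-n}Dg^n$ preserves the radial direction and has norm $1$ on it. On the quotient, its norm is $d^{-n}$ times the spherical derivative of the $n$-th iterate of the Latt\`es map. That derivative is $O(d^n)$, because the spherical derivative of $\wp$ is comparable to the distance to the $2$-torsion points. So the norm of the cocycle grows at most linearly in $n$.

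Hence, over each sink of $h$, the corresponding cycle of lines is uniformly contracted in the normal directions. It is an attracting set with a dense orbit and entropy $\log d$. For $k>5$, add homogeneous coordinates on which the map is $t\mapsto t^d$.
\end{proof}

\subsection{Open questions}
Theorem \ref{th-main} leaves out finitely many pairs $(k,d)$.

\begin{question}
Is there an open set of quadratic endomorphisms of $\Pb^2$ which all have infinitely many sinks?
\end{question}

Our corrections use the letter $\Psi$, whose Jacobian is not constant, in an essential way. Moreover, the renormalizations of a dissipative map with constant Jacobian degenerate. So the next question needs another idea.

\begin{question}
Are the polynomial automorphisms of $\Cb^2$ with finitely many sinks dense in each degree?
\end{question}

Finally, the maps in Corollary \ref{cor-chaos} preserve a family of lines, and we do not know whether such a structure is necessary.

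\begin{question}
Does a generic endomorphism of $\Pb^k$ have only finitely many minimal quasi-attractors of positive entropy?
\end{question}

\end{document}
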